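# Trace reconstruction with exp(log^{2+ε} n) samples and time

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every ε > 0, any n-bit string can be reconstructed from exp(O(log^{2+ε} n)) traces, in time exp(O(log^{2+ε} n)), over any fixed channel with independent deletions, insertions and substitutions. A uniformly random string can be reconstructed from exp(O((log log n)^{2+ε})) traces in time n^{1+o(1)}. The decoder solves one semidefinite program per bit.

## 1. Introduction

Strings have entries ±1. The channel has a retention probability $p\in(0,1]$, an insertion probability $\iota\in[0,1)$ and a flip probability $\nu\in[0,1/2)$. It repeats the following step until the input is exhausted. With probability $\iota$ it generates a uniform symbol. Otherwise it reads the next input symbol and flips it with probability $\nu$. In either case, it outputs the symbol with probability $p$.

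The output is a *trace*, and the problem is to recover the input from independent traces. The case $\nu=0$ is the insertion-deletion channel of [R]. The case $\iota=\nu=0$ is the deletion channel.

### Previous results

**Worst case.** De, O'Donnell and Servedio [DOS] and Nazarov and Peres [NP] showed that $\exp(O(n^{1/3}))$ traces suffice. Chase [C1] obtained $\exp(\tilde O(n^{1/5}))$ for deletions, and Rubinstein [R] extended this to insertions. For deletions, Burudgunte, Valiant and Wang [BVW] recently proved the bound $\exp(p^{-7/3}(\log_2 n)^c)$ with an unspecified constant $c$. They left quasipolynomial running time open.

**Random strings.** The best bound is Rubinstein's $\exp(\tilde O(\log^{1/5}n))$ [R], which improved on [PZ, HPPZ].

**Lower bounds.** Chase [C2] proved $\tilde\Omega(n^{3/2})$ in the worst case and $\tilde\Omega(\log^{5/2}n)$ for random strings.

I also recall unrefereed 2026 manuscripts from OpenAI on the deletion channel. They announce an upper bound $\exp(O(\log^3 n\,(\log\log n)^6))$, a quasipolynomial-time decoder, and a lower bound $n^{\Omega(\log\log n)}$. I quote these from memory and could not check them. Nothing below depends on them.

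### New results

**Theorem 1.** Fix $\varepsilon>0$, $\iota$ and $\nu$. There is $C$ such that, for all $n\ge2$ and $p\in(0,1]$, every $x\in\{\pm1\}^n$ can be reconstructed with probability at least $1-1/n$ from
$$\exp\big(Cp^{-1}\log^{2+\varepsilon}n\big)$$
traces. For a fixed channel with rational parameters, the expected running time is $\exp(O(\log^{2+\varepsilon}n))$.

**Theorem 2.** Fix $\varepsilon>0$ and a channel. A uniformly random $x\in\{\pm1\}^n$ can be reconstructed with probability $1-O(1/n)$ from
$$\exp\big(O((\log\log n)^{2+\varepsilon})\big)$$
traces. For rational parameters, the expected running time is $n\exp(O((\log\log n)^{2+\varepsilon}))$.

The linear dependence on $1/p$ also gives a bound for population recovery, where each trace comes from a fresh draw of an unknown distribution on strings. Narayanan [N] obtained $\exp(\tilde O(n^{1/3})\ell^2)$ for support size $\ell$.

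**Corollary 3.** Over the deletion channel, a distribution on at most $\ell$ strings of length $n$ can be learned to total variation distance $\gamma$, with probability $2/3$, from $\gamma^{-2}\exp(O(\ell^2p^{-1}\log^{2+\varepsilon}n))$ traces.

I do not claim that the exponent 2 is optimal.

### Method

Two ideas come from [BVW]. One is to zoom out from the first unknown bit, nearly squaring the scale at each step by multiplying statistics. The other is that a discrepancy which vanishes on a half-line cannot have a mostly tiny Fourier transform. The channel identity extends those of [DOS, NP, C1, R], and the alignment of random strings follows the scheme of [PZ, HPPZ, R].

There are three new ingredients.

1. A fourth-order amplification step multiplies the logarithm of the signal by only $4+\varepsilon$. Over $\log_2\log n$ steps, this gives the exponent $2+O(\varepsilon)$. The step needs only Cauchy–Schwarz, so it applies to a semidefinite relaxation.
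2. A resolvent expansion removes all oscillation at small scales. Products of many statistics then remain cheap to estimate.
3. The channel is inverted only once, at the end, by the three-lines theorem.

**Conventions.** Fix a rational $\varepsilon\in(0,1/5)$. We prove the results with $5\varepsilon$ in place of $\varepsilon$. Put $q=1-p$ and $\theta=1-2\nu$. Constants may depend on $\varepsilon,\iota,\nu$. They depend on $p$ only in running times and in the proof of Theorem 2. We write $\mathrm i=\sqrt{-1}$.

## 2. The decoder

A finite set $S=\{t_1<\dots<t_m\}$ of positive integers has *gaps* $g_i=t_i-t_{i-1}$, where $t_0=0$. Its *weight* is $W(S)=\prod_i(1+g_i)$.

Deleting a point does not increase $W$. Each gap of $S\cup S'$ is at most the gap of $S$ or $S'$ that ends at the same point. Hence
$$W(S\triangle S')\le W(S)W(S').$$
Also $2^{|S|}\le W(S)$ and $\max S<W(S)$. Since $\sum_SW(S)^{-2}=\sum_m(\pi^2/6-1)^m<3$, at most $3D^2$ sets have weight at most $D$.

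Let $\mathcal A$ be the algebra of complex multilinear series $P=\sum_SP_Sy^S$ with $|P|_1=\sum|P_S|<\infty$. Here $y^S=\prod_{t\in S}y_t$ and $y_t^2=1$. Put $\|P\|=\sum|P_S|W(S)$. Both norms are submultiplicative. Write $P^{[j]}$ for the result of replacing each $y_t$ by $y_{t+j}$.

Let $a(g,h)$ be the probability that input symbol $g$ is output at position $h$. For a set $U$ with gaps $h_1,\dots,h_m$, the trace $\tilde y$ of an infinite string $y$ has the moment
$$M_U(y):=\mathbb E\prod_{u\in U}\tilde y_u=\sum_{|S|=m}y^S\prod_{i=1}^m\theta\,a(g_i,h_i).\tag{1}$$
This holds because an inserted symbol at any position of $U$ makes the conditional expectation zero.

Clearly $|M_U|_1\le1$. The $h$-th output takes $h/p$ steps on average, so $\sum_ga(g,h)(1+g)\le1+h/p$. For a distribution $\pi$ on $\{0,\dots,\eta\}$, put $M_U^\pi=\sum_j\pi(j)M_U^{[j]}$. Then
$$\|M_U^\pi\|\le(1+\eta)\,p^{-|U|}\,W(U).\tag{2}$$

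Let $\eta\ge\eta_0$ be an integer, where $\eta_0$ is a large constant. With another large constant $C_1$, set
$$k=\lceil(\log\eta)^{2+5\varepsilon}\rceil,\qquad d=10k\eta^2,\qquad D=\lceil e^{C_1k/p}\rceil .$$

**Proposition 4.** Let $x$ be an infinite string. Suppose we are given $x_1,\dots,x_{d-1}$, the distribution $\pi$, and numbers $\hat M_U$ within $1/D$ of $M_U^\pi(x)$ for all $U$ with $W(U)\le D$. Then we can determine $x_d$. For a fixed rational channel and rational data, the time is polynomial in $D$ and the input size.

Put $D'=(1+\eta)D^2p^{-\log_2D}$. The decoder finds real numbers $e_S$, for $W(S)\le D'$, such that:

- **(a)** $|e_S|\le1$, and $e_S=x^S$ when $S\subseteq[1,d-1]$;
- **(b)** the matrix $(e_{S\triangle S'})_{W(S),W(S')\le D}+D^{-1}I$ is positive semidefinite;
- **(c)** $\big|\sum_{W(S)\le D'}(M_U^\pi)_S\,e_S-\hat M_U\big|\le3/D$ whenever $W(U)\le D$.

It outputs the sign of $e_{\{d\}}$.

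By (2), the coefficients omitted in (c) have total absolute value at most $1/D$. So any point that satisfies (a) and is within $D^{-4}$ of $(x^S)_S$ in every coordinate is feasible. The feasible set therefore contains a cube of side $D^{-4}$ in the free variables. The ellipsoid method [GLS] finds a feasible point in the stated time.

Take any feasible point. For $W(S)>D'$, put $e_S=x^S$ if $S\subseteq[1,d-1]$, and $e_S=0$ otherwise. Define
$$\mathcal EP=\sum_SP_Se_S,\qquad \partial P=\mathcal EP-P(x).$$
These functionals have three properties.

- **(E1)** $|\partial P|\le2|P|_1$, and $\partial P=0$ if $P$ involves only $y_1,\dots,y_{d-1}$.
- **(E2)** There is a positive semidefinite Hermitian form with $|\langle P,Q\rangle-\mathcal E[P\bar Q]|\le3\|P\|\|Q\|/D$.
- **(E3)** $|\partial M_U^\pi|\le5W(U)/D$ for every $U$.

For (E2), use the matrix in (b) and ignore coefficients of weight above $D$. For (E3), use (c) when $W(U)\le D$, and (E1) otherwise.

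It remains to show that $|\partial y_d|<1$. **In Sections 3–6 we assume $|\partial y_d|\ge1$ and derive a contradiction.**

## 3. Features and atoms

A *feature* is a sequence $f(t)\in\mathcal A$, zero for $t\le0$, such that $|f(t)|_1\le1$ and $f(t)$ involves only $y_1,\dots,y_t$. Features are closed under pointwise products and conjugation. They are also closed under the filters
$$K_sf(t)=(1-e^{-\alpha})\sum_{g\ge1}e^{-s(g-1)}f(t-g),\qquad s=\alpha+\mathrm i\omega,\quad\alpha>0 .$$

Define
$$H_f(s)=\sum_{u\ge0}\partial f(d+u)\,e^{-su}.$$
If $\operatorname{Re}s=1/\rho$, then $|H_f(s)|\le2(1+\rho)$. Call $f$ **$(\rho,L)$-visible** if
$$|H_f(s)|\ge e^{-L}\quad\text{for some $s$ with }\operatorname{Re}s=1/\rho,\ \ |\operatorname{Im}s|\le L^2/\rho .$$
This property persists when $L$ increases.

An *atom* of length $m$ is specified by $\chi\in\{0,1\}^m$ and *parameters* $s_i=\alpha_i+\mathrm i\omega_i$ with $\alpha_i>0$, for $2\le i\le m$. It is the feature
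$$f(t)=\sum_{0<t_1<\dots<t_m=t}\ \prod_{i=1}^my_{t_i}^{\chi_i}\prod_{i=2}^m(1-e^{-\alpha_i})e^{-s_i(t_i-t_{i-1}-1)}.\tag{3}$$
Equivalently, atoms are built from the features $1$ and $y_t$ by applying filters and multiplying by $y_t$.

The *cost* of an atom is $\sum_i\log(2+1/\alpha_i)$. Its *curvature* is $\max_i\omega_i^2/\alpha_i$, or $0$ if $m=1$. The absolute weights in (3) are the probabilities of independent geometric gaps with means at most $1+1/\alpha_i$. So an atom of cost $c$ satisfies
$$m\le1+2c,\qquad\|f(t)\|\le(1+t)e^c.\tag{4}$$

**Lemma 5.** The product of two atoms is a linear combination of atoms, with coefficients of total absolute value at most 1. Each parameter of these atoms is a parameter of one factor, or a sum of one parameter from each. Their costs and curvatures are at most the sums of those of the factors.

*Proof.* Let $z=e^{-s}$ and $z'=e^{-s'}$. Splitting according to which gap is shorter gives
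$$K_sf\cdot K_{s'}f'=K_{s+s'}\left(\frac{(1-|z|)(1-|z'|)\,ff'+(1-|z|)z'\,fK_{s'}f'+z(1-|z'|)\,f'K_sf}{1-|zz'|}\right).$$
The three coefficients have absolute values summing to 1. The parameter $s+s'$ costs no more than either $s$ or $s'$. Now induct on the total length. The curvature bound follows from
$$\frac{(\omega+\omega')^2}{\alpha+\alpha'}\le\frac{\omega^2}{\alpha}+\frac{\omega'^2}{\alpha'}.\tag{5}$$
∎

**Lemma 6.** Let $s=\alpha+\mathrm i\omega$ with $0<\alpha\le6$ and $|\omega|\le B\alpha$, where $B\ge1$. There is a real $s^*\ge\alpha$ such that
$$K_s=\sum_{j\ge0}b_jK_{s^*}^{\,j+1},\qquad|b_j|\le e^{-j/(100B^2)}.$$

*Proof.* Put $z=e^{-s}$ and $u=1-|z|\ge\alpha/7$. Put $\beta=|z|/(1+\omega^2/u)$ and $v=1-\beta$. Then $v-u=\beta\omega^2/u$, so $1\le v/u\le50B^2$. Also
$$|z-\beta|^2\le(v-u)^2+\beta\omega^2=v(v-u).$$
Hence $|z-\beta|/v\le e^{-1/(100B^2)}$. Take $s^*=-\log\beta$. With $X$ the unit delay, the required expansion is
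$$\frac{uX}{1-zX}=\frac uv\sum_{j\ge0}\Big(\frac{z-\beta}v\Big)^j\Big(\frac{vX}{1-\beta X}\Big)^{j+1}.\qquad∎$$

## 4. The amplification step

Fix an integer $T$ with $(2^T-1)\varepsilon>10$. Let $L_*$ be a large constant.

**Lemma 7.** Let $L_*\le L\le k$ and $1/2\le\sigma\le R\le e^{\varepsilon L/40}$. Put
$$L'=(4+\varepsilon)L,\qquad\rho_i=\sigma L^{-4(T-i)}\ \ (0\le i\le T),\qquad\Omega=L^3/\rho_0=L^{4T+3}/\sigma.$$
For $0\le i<T$, let $f_i$ be a $(\rho_i,L)$-visible atom of cost at most $k$. Then there is an $(R,L')$-visible feature of the form
$$g=g_r\cdot A_{r-1}\big(g_{r-1}\cdots A_1(g_1)\big),\qquad1\le r\le4.\tag{6}$$
Here each $g_l$ is some $f_i$ or $\bar f_i$. Each $A_l$ is the identity, or a filter $K_s$ with $1/R\le\operatorname{Re}s\le3/R$ and $|\operatorname{Im}s|\le6\Omega$.

*Proof.* Suppose that no feature (6) is $(R,L')$-visible.

Let $\xi$ be a centred Gaussian with standard deviation $R/L$, and let $w(u)=\Pr[|u-\xi|\le R]$. Then $\sum_{u\in\mathbb Z}w(u)\le2R+1\le4R$. For $|\omega|\le\Omega$, define
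$$G_i(\omega)=\frac1{4R}\sum_{u\in\mathbb Z}w(u)e^{-\mathrm i\omega u}f_i(d+u)\in\mathcal A,$$
and let $F_i(\omega)$ be its value at $x$. We have $|G_i(\omega)|_1\le1$. By (4), $\|G_i(\omega)\|\le2(d+R)e^k\le4e^{2k}$.

Assign *frequency* $\omega$ to $G_i(\omega)$ and $-\omega$ to its conjugate. The frequency of a product of these factors is the sum of their frequencies. The empty product $1$ has frequency $0$.

**Step 1: products of nearly zero frequency have small discrepancy.** Let $\Pi$ be a product of $r\le4$ factors with frequencies $\omega_l$, where $|\sum\omega_l|\le1/R$. We claim that
$$|\partial\Pi|\le CL^4e^{-L'}.\tag{7}$$

For real $|\beta|\le4/R$, Fourier inversion of $w(u)e^{\beta u}$ gives
$$w(u)=\int w_\beta(v)e^{-(\beta+\mathrm iv)u}\,dv,\qquad|w_\beta(v)|\le CRe^{-(vR/L)^2/2}.$$
So $\int|w_\beta|\le CL$, and the range $|v|>L^2/R$ contributes at most $CLe^{-L^2/2}$.

Expand $\partial\Pi$ as a sum over $u_1,\dots,u_r$, and split it according to their order, allowing ties. In each of the boundedly many pieces, relabel so that $u_1\le\dots\le u_r$. By (E1), only terms with $u_r\ge0$ survive.

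Insert the integral for each $w(u_l)$, taking $\beta_l=-1/R$ for $l<r$ and $\beta_r=r/R$. With $\zeta_l=\beta_l+\mathrm i(\omega_l+v_l)$, summation by parts gives
$$\sum_l\zeta_lu_l=su_r+\sum_{l<r}s_l(u_{l+1}-u_l),\qquad s=\sum_l\zeta_l,\quad s_l=-(\zeta_1+\dots+\zeta_l).$$
Here $\operatorname{Re}s=1/R$ and $\operatorname{Re}s_l=l/R$, so everything converges absolutely.

The sum over the $u_l$ is a multiple of $H_g(s)$, where $g$ is built as in (6). A tie gives the identity. A strict inequality gives the filter $K_{s_l}$ and a scalar of modulus $1/(e^{l/R}-1)\le R$. The normalization $(4R)^{-r}$ absorbs these scalars.

If all $|v_l|\le L^2/R$, then $|\operatorname{Im}s_l|\le6\Omega$ and $|\operatorname{Im}s|\le L'^2/R$. Our supposition then gives $|H_g(s)|<e^{-L'}$. Elsewhere we use $|H_g(s)|\le2(1+R)$. This proves (7).

Let $P$ and $Q$ each be a product of at most two factors. For large $C_1$, the error in (E2) is at most $e^{-L'}$. If the frequencies of $P$ and $Q$ differ by at most $1/R$, then (7) gives
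$$|\langle P,Q\rangle-P(x)\overline{Q(x)}|\le\delta:=C_2L^4e^{-L'},$$
where $C_2\ge1$ is a constant and $\delta\le1$. Write $|P|_*=\langle P,P\rangle^{1/2}$. For such $P,Q$ and scalars $b,b'$, expanding the square shows that
$$bP(x)=b'Q(x)\quad\Longrightarrow\quad|bP-b'Q|_*\le\sqrt\delta\,(|b|+|b'|).\tag{8}$$

**Step 2: the discrepancy has a large geometric mean.** Put $I_i=[-L^3/(2\rho_i),\,L^3/(2\rho_i)]$. For $i<T$, let $s$ witness the visibility of $f_i$. The function
$$h(z)=\frac1{8R}\sum_{u\ge0}w(u)\,\partial f_i(d+u)\,e^{-zu}$$
is analytic and bounded by 1 on $\operatorname{Re}z\ge0$. By (E1), $h(\mathrm i\omega)=\partial G_i(\omega)/2$.

We have $1-w(u)\le2e^{-L^2/8}$ for $0\le u\le R/2$, and $R/\rho_i\ge L^4$. Therefore $|8Rh(s)-H_{f_i}(s)|\le e^{-L}/2$, and so $|h(s)|\ge e^{-L}/(16R)$.

By subharmonicity, $\log|h(s)|$ is at most the average of $\log|h(\mathrm i\omega)|$ under the Cauchy law with centre $\operatorname{Im}s$ and scale $1/\rho_i$. This law puts mass $O(L^{-3})$ outside $I_i$. Let $\lambda_i$ be the law conditioned on $I_i$. Since $\log|h|\le0$, we obtain
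$$\int\log|\partial G_i(\omega)|\,d\lambda_i(\omega)\ge\log\frac{e^{-L}}{CR}.\tag{9}$$

If $\tau\in I_{i+1}$, then $|\tau|\rho_i\le1/L$. So translation by $\tau$ changes $\lambda_i$ by $O(1/L)$ in total variation.

**Step 3: bootstrapping.** For a small constant $c_1>0$, put
$$\gamma=14\Omega R\sqrt\delta,\qquad\Gamma=\frac{c_1e^{-2L}}{(R\gamma)^2},\qquad\mu_0=\sqrt\delta,\qquad\mu_{i+1}=\Gamma\mu_i^2.$$
Since $R^4\le e^{\varepsilon L/10}$ and $\Omega\le2L^{4T+3}$, we have $\Gamma\mu_0\ge e^{\varepsilon L/4}$. So the $\mu_i$ strictly increase, and
$$\mu_T=\mu_0(\Gamma\mu_0)^{2^T-1}>1.$$
We reach a contradiction by proving inductively that $\mu_i\le1$ for $i\le T$, together with the following bound for $i<T$:
$$|\partial G_i(\omega)|\le\frac\gamma{\mu_i}\max(|F_i(\omega)|,\mu_i)\qquad(\omega\in I_i).\tag{10}$$

For $i=0$, we have $|1|_*^2\le2$ and $|G_0(\omega)|_*^2\le|F_0(\omega)|^2+\delta$. Cauchy–Schwarz and (E2) give $|\partial G_0(\omega)|\le3|F_0(\omega)|+3\sqrt\delta$, which implies (10).

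Assume both claims for some $i<T$, and put $\tilde F=\max(|F_i|,\mu_i)$. Then $\log\tilde F$ takes values in $[-L',0]$. By (9) and (10),
$$\int\log\tilde F\,d\lambda_i\ge\log\frac{e^{-L}\mu_i}{CR\gamma}.$$
Translation by $\tau\in I_{i+1}$ changes this integral by $O(1)$. So if $c_1$ is small enough, each such $\tau$ has a point $a_\tau\in I_i$ with
$$\tilde F(a_\tau)\,\tilde F(a_\tau+\tau)\ge\Gamma\mu_i^2=\mu_{i+1}=:\mu.$$

Both factors are at most 1. Hence $\mu\le1$, and both factors exceed $\mu_i$. Thus
$$Q_\tau=G_i(a_\tau+\tau)\,\overline{G_i(a_\tau)}$$
has frequency $\tau$ and satisfies $|Q_\tau(x)|\ge\mu$. Put $Z_\tau=Q_\tau/Q_\tau(x)$.

By (8), $|Z_0-1|_*\le2\sqrt\delta/\mu$. Likewise $|Z_\tau-Z_{\tau'}|_*\le2\sqrt\delta/\mu$ whenever $|\tau-\tau'|\le1/R$. This needs no relation between $a_\tau$ and $a_{\tau'}$. Walking from $0$ to $\tau$ in steps of length at most $1/R$ gives
$$|Z_\tau-1|_*\le6\Omega R\sqrt\delta/\mu .$$

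If $i+1<T$, write $G=G_{i+1}(\tau)$ and $F=F_{i+1}(\tau)$. By (8), $|G-FZ_\tau|_*\le\sqrt\delta\,(1+|F|/\mu)$. Therefore
$$|G-F|_*\le8\Omega R\sqrt\delta\,\max(|F|,\mu)/\mu .$$
Finally, $|\partial G|=|\mathcal E[G-F]|\le\sqrt2\,|G-F|_*+2\delta$. This gives (10) for $i+1$ and completes the induction. ∎

## 5. Iteration

**Lemma 8.** There is an $(\eta^2,k)$-visible atom with cost at most $k$ and curvature at most 1, all of whose parameters have real part at least $\eta^{-2}$.

*Proof.* Let $\mathsf S(\sigma,L,c,\kappa)$ be the following statement. For every $\rho\in(0,\sigma]$ there is a $(\rho,L)$-visible atom with cost at most $c$ and curvature at most $\kappa$, whose parameters have real part at least $1/\rho$.

For $\rho\le1/2$, the atom $f(t)=y_t$ satisfies $|H_f(1/\rho)|\ge1-2/(e^2-1)>1/e$. So $\mathsf S(1/2,1,0,0)$ holds.

Put $b=8T+9$. Suppose that $\mathsf S(\sigma,L,c,\kappa)$ holds with $L_*\le L\le k$ and $c\le k$, and let $1/2\le\sigma\le\sigma'\le e^{\varepsilon L/40}$. We claim:

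- **(A)** $\mathsf S\big(\sigma',\ (4+\varepsilon)L,\ 4c+L,\ 4\kappa+L^b\sigma'/\sigma^2\big)$ holds.
- **(B)** If $\kappa=0$, then $\mathsf S\big(\sigma',\ 7L,\ 4c+L^b(\sigma'/\sigma)^2,\ 0\big)$ holds.

Only scales $R\in(\sigma,\sigma']$ need attention. Let $g$ be the feature given by Lemma 7.

For (A), expand $g$ into atoms by Lemma 5. One of them is $(R,L')$-visible. Its cost is at most $4c+3\log(2+R)$, and its curvature is at most $4\kappa+36\Omega^2R$.

For (B), first expand each filter in (6) by Lemma 6 with $B=6\Omega R$. Then apply Lemma 5. All resulting atoms have real parameters. Their coefficients have total absolute value at most $(101B^2)^3\le e^L$.

The terms in which some index $j$ from Lemma 6 exceeds $800B^2L$ contribute at most $6(1+R)e^{-7L}\le e^{-L'}/2$ to $H_g$. So one of the remaining atoms is $(R,7L)$-visible. Its cost is at most $4c+3(800B^2L+1)\log(2+R)$.

In both cases all real parts are at least $1/R$. This proves (A) and (B).

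*Small scales.* Put $\Lambda=\log\eta$. Start from $\sigma=1/2$ and $L=(\log\Lambda)^2$. Apply (B) with ratios $\sigma'/\sigma\le\Lambda^\varepsilon$ until $\sigma=\Lambda^{3b+4}$. This takes a bounded number of steps. For large $\eta$, we obtain
$$\mathsf S(\Lambda^{3b+4},\Lambda^{3\varepsilon},\Lambda^{3\varepsilon},0).$$

*Large scales.* For $0\le j\le J=\lceil\log_2\Lambda\rceil$, put
$$\sigma_j=\Lambda^{3b+3+2^j},\qquad L_j=(4+\varepsilon)^j\Lambda^{3\varepsilon}.$$
We have $L_j\le5\Lambda^{2+4\varepsilon}$. So for large $\eta$,
$$L_j/\varepsilon\le k,\qquad\log\sigma_{j+1}\le\varepsilon L_j/40,\qquad L_j^b\,\sigma_{j+1}/\sigma_j^2\le\Lambda^{-3}.$$
By induction, (A) gives $\mathsf S(\sigma_j,L_j,L_j/\varepsilon,(4^j-1)\Lambda^{-3})$. At $j=J$ the curvature is at most $4/\Lambda\le1$, and $\sigma_J\ge\Lambda^\Lambda\ge\eta^2$. ∎

## 6. Inverting the channel

The number of outputs produced by one input symbol and the insertions before it has generating function
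$$\phi(w)=\frac{(1-\iota)(q+pw)}{1-\iota(q+pw)}.$$
Consequently
$$\sum_ha(g,h)w^{h-1}=\phi(w)^{g-1}\psi(w),\qquad\psi(w)=\frac{p(1-\iota)}{1-\iota(q+pw)}=p\big(1-\iota+\iota\phi(w)\big).\tag{11}$$
These series have radius of convergence greater than 1.

For $\chi\in\{0,1\}^m$ and $|z_i|<1$, define
$$\Phi(z)=\sum_{0=t_0<t_1<\dots<t_m}\ \prod_{i=1}^my_{t_i}^{\chi_i}z_i^{t_i-t_{i-1}-1}.$$
Then $|\Phi(z)|_1\le\prod_i(1-|z_i|)^{-1}$.

**Lemma 9.** If $z_i=\phi(w_i)$ with $|w_i|<1$, then $\Phi(z)=\sum_Uc_UM_U$, where
$$\sum_U|c_U|W(U)\le(C/p)^m\prod_i(1-|w_i|)^{-2}(1-|z_i|)^{-1}.$$

*Proof.* Each trailing zero of $\chi$ contributes a scalar factor $(1-z_i)^{-1}$, and $M_\emptyset=1$. So we may assume $\chi_m=1$.

Using matrix units $E_{ij}$, define the $(m+1)\times(m+1)$ matrices
$$Z=\operatorname{diag}(z_1,\dots,z_m,1)+\sum_{\chi_i=0}E_{i,i+1},\qquad N=\sum_{\chi_i=1}E_{i,i+1}.$$
Let $r=\sum\chi_i$. The series $\Phi(z)$ is homogeneous of degree $r$. If $S$ has gaps $g_1,\dots,g_r$, the coefficient of $y^S$ is the $(1,m+1)$ entry of $Z^{g_1-1}N\cdots Z^{g_r-1}N$.

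Put
$$B=\big((1-\iota)I+\iota Z\big)^{-1},\qquad Y=(ZB-qI)/p,\qquad N'=BN/(p\theta).$$
Then $Y$ is upper triangular with diagonal $w_1,\dots,w_m,1$. Also $\phi(Y)=Z$ and $\theta\psi(Y)N'=N$. By (11),
$$Z^{g-1}N=\sum_h\theta\,a(g,h)\,Y^{h-1}N'.$$
Comparing with (1) gives the expansion, with $c_U$ the $(1,m+1)$ entry of $Y^{h_1-1}N'\cdots Y^{h_r-1}N'$. The bound below justifies the rearrangement.

The matrix $B^{-1}$ is bidiagonal. By (11), its diagonal entries have modulus at least $(1-\iota)/2$. So the $(i,j)$ entries of $Y$ and $N'$ have modulus at most $(C/p)^{j-i}$ for $j>i$. The matrix $N'$ is strictly upper triangular.

Expand all the $c_U$ as sums over paths from state $1$ to state $m+1$. There are at most $3^m$ ways to choose the visited states and the matrix used to leave each one. The jumps contribute at most $(C/p)^m$. If a path stays $n_i$ times at a visited state $i\le m$, then $W(U)\le\prod_i(2+n_i)$. Summing with $\sum_{n\ge0}(2+n)|w|^n\le2(1-|w|)^{-2}$ finishes the proof. ∎

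**Proof of Proposition 4.** Put $\Delta P=\sum_j\pi(j)\,\partial P^{[j]}$ and $R=\eta^2$. Let $f$ be the atom of Lemma 8, written as in (3), and let $s$ witness its visibility. Then $m\le2k+1$. Set
$$P=\sum_te^{-st}f(t),\qquad z_1=e^{-s},\qquad z_i=e^{-s-s_i}\quad(i\ge2).$$
The series $P$ equals $\Phi(z)$ times a scalar of modulus at most 1. We bound $|\Delta\Phi(z)|$ from both sides.

*Lower bound.* Let $t\ge d$ and $0\le j\le\eta$. The difference $f(t)-f(t-j)^{[j]}$ consists of the terms of (3) with $t_1\le j$. In those terms, $t_m-t_1\ge d-\eta\ge9kR$.

Each geometric gap $X$ has rate at least $1/R$, so $\mathbb Ee^{X/(2R)}\le2e^{1/(2R)}\le e$. By Markov's inequality, the difference has $|\cdot|_1$-norm at most $e^{2k-9k/2}$. Using (E1) for $t<d$, we get
$$\partial P^{[j]}=e^{-s(d-j)}\big(H_f(s)+O(Re^{-5k/2})\big).$$
Now $|H_f(s)|\ge e^{-k}$, $|e^{-sd}|=e^{-10k}$ and $|sj|\le(1+k^2)/\eta=o(1)$. Averaging over $j$ gives
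$$|\Delta\Phi(z)|\ge|\Delta P|\ge e^{-11k}/2.\tag{12}$$

*Upper bound.* Let $v(z)=(1+z)/(1-z)$ and $v_i=v(z_i)$. We have $(\operatorname{Im}s)^2/\operatorname{Re}s\le k^4/R\le1$. By (5), each $z_i$ has the form $e^{-\alpha-\mathrm i\omega}$ with $\omega^2\le2\alpha$. Hence
$$\operatorname{Re}v_i=\frac{\sinh\alpha}{\cosh\alpha-\cos\omega}\ge\frac12 .$$
The cost bound gives $V:=\prod_i(1+|v_i|)\le2^m(2+R)e^k\le e^{Ck}$.

On the strip $-1/4\le\operatorname{Re}\lambda\le3/p$, define $z_i(\lambda)$ by $v(z_i(\lambda))=v_i+\lambda$. For any $|z|<1$,
$$(1-|z|)^{-1}\le\frac{|v(z)+1|^2}{2\operatorname{Re}v(z)}.$$
Therefore
$$(1-|z_i(\lambda)|)^{-1}\le C(1+|v_i|)^2|1+\lambda|^2.\tag{13}$$
So the analytic function $\Psi(\lambda)=(1+\lambda)^{-6m}\Delta\Phi(z(\lambda))$ is bounded by $C^mV^6$ on the strip.

A direct calculation shows that $z=\phi(w)$ is equivalent to
$$v(w)+1=\frac p{1-\iota}\big(v(z)+1-2\iota\big).$$
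On the line $\operatorname{Re}\lambda=3/p$, we therefore have $z_i(\lambda)=\phi(w_i)$ with $\operatorname{Re}v(w_i)\ge1$. The bound (13) then also holds for $w_i$. Lemma 9 and (E3) give $|\Psi(\lambda)|\le(C/p)^mV^6/D$ on that line.

Apply Hadamard's three-lines theorem at $\lambda=0$. The right edge has weight $p/(p+12)$, which lies in $[p/13,p]$. Since $p^{-p}<2$, we obtain
$$|\Delta\Phi(z)|=|\Psi(0)|\le C^mV^6D^{-p/13}\le e^{(C'-C_1/13)k},$$
where $C'$ does not depend on $C_1$. For large $C_1$ this contradicts (12). Hence $|\partial y_d|<1$, and $e_{\{d\}}$ has the sign of $x_d$. ∎

## 7. Proofs of the main results

A trace of a concatenation is the concatenation of independent traces. So we can pad the unknown string with known strings by simulation.

### Theorem 1

Take $\eta=\max(n,\eta_0)$, and let $\pi$ be the point mass at $0$. To recover $x_i$ from the earlier bits, apply Proposition 4 to the string $1^{d-i}\,x\,1^\infty$.

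Use the empirical moments of $D^3$ traces. Only the first $D$ symbols of each padded trace are needed. By Hoeffding's inequality, the at most $3nD^2$ estimates are all within $1/D$, except with probability $6nD^2e^{-D/2}\le1/n$. Finally, $\log D=O(p^{-1}\log^{2+5\varepsilon}n)$. ∎

### Theorem 2

Let $n$ be large. Put $r=p/(1-\iota)$, $\ell=\lceil\log^6n\rceil$, $\ell'=\lceil2r\ell\rceil$ and $\eta=3\ell$. Then $\log D=\Theta((\log\log n)^{2+5\varepsilon})$.

Prepend $d$ known uniform bits, and append uniform bits as needed. Call the resulting infinite uniform string $x$. For $b=1,\dots,n$, we recover $x_{b+d}$ from the earlier bits.

**Alignment.** For a trace $\tilde x$ and $h\ge0$, define
$$\Theta_b(h)=\sum_{\substack{1\le t\le\ell,\ 1\le u\le\ell'\\|u-rt|\le\ell^{2/3}}}x_{b+t}\,\tilde x_{h+u},\qquad\tau_b=\ell'+\min\{h:\Theta_b(h)\ge p\theta\ell/2\}.$$
Let $J_b$ be the length of the part of the trace produced by $x_1,\dots,x_b$. Call a run of the channel *good* if, for all $0\le b\le n$:

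1. $|J_{b+t}-J_b-rt|\le\ell^{2/3}$ for $0\le t\le3\ell$;
2. $\Theta_b(J_b)\ge p\theta\ell/2$;
3. $\Theta_b(h)<p\theta\ell/2$ for $0\le h\le J_b-\ell'$.

The increments of $J_b$ are independent, with mean $r$ and exponential tails. By Bernstein's inequality, each instance of condition 1 fails with probability $e^{-\Omega(\ell^{1/3})}$.

Condition on an insertion, deletion and flip pattern that satisfies condition 1. Then $\Theta_b(h)=\xi^\top A\xi$, where $\xi$ lists the independent input and inserted signs. The matrix satisfies $\|A\|_F^2=O(\ell^{5/3})$ and $\|A\|_{\rm op}=O(\ell^{2/3})$.

In condition 3 the mean is zero. In condition 2 the mean is the number of retained unflipped symbols among $x_{b+1},\dots,x_{b+\ell}$, minus the number of retained flipped ones. This is at least $3p\theta\ell/4$, except on patterns of probability $e^{-\Omega(\ell)}$.

The Hanson–Wright inequality [RV] states that
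$$\Pr\big[|\xi^\top A\xi-\operatorname{tr}A|>u\big]\le2\exp\Big(-c_0\min\big(u^2/\|A\|_F^2,\ u/\|A\|_{\rm op}\big)\Big).$$
Take $u=p\theta\ell/5$ and a union bound over polynomially many events. A run is then bad with probability $e^{-\Omega(\log^2n)}\le n^{-4}$. By Markov's inequality, outside a set of strings of measure $n^{-2}$, a run is bad with conditional probability at most $n^{-2}$. Fix such an $x$.

**Recovery.** Let $b+X_b$ be the number of input symbols read when output number $\tau_b$ is produced. In a good run,
$$J_b<\tau_b\le J_b+\ell'\le J_{b+3\ell},$$
so $0\le X_b\le\eta$. The moment of this output is a stopping time. Given $X_b=j$, the rest of the trace is therefore a fresh trace of $x_{b+j+1},x_{b+j+2},\dots$.

For $j\le\eta$, the event $X_b=j$ depends only on the run on $x_1,\dots,x_{b+\eta+1}$. These bits are known, since $\eta+1<d$.

Use $D^4$ real traces and $D^4$ simulated runs, extending the simulated runs as bits are recovered. Until a decoding error occurs, they coincide with independent runs on $x$. Let $\pi$ be the empirical law of $X_b$ in the simulated runs. Let $\hat M_U$ be the empirical mean of $\prod_{u\in U}\tilde x_{\tau_b+u}$ over the real traces.

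With probability $1-O(1/n)$, all runs are good and Hoeffding's inequality gives, for all $b$ and all $W(U)\le D$,
$$|\hat M_U-M_U^\pi(x_{b+1},x_{b+2},\dots)|\le(\eta+2)D^{-3/2}\le1/D .$$
Proposition 4 then recovers every $x_{b+d}$ in turn.

In a good run, $|\tau_b-\tau_{b-1}|=O(\ell)$. So each alignment needs to examine only $O(\ell)$ positions, and the total time is $nD^{O(1)}$. ∎

### Corollary 3

As in [BVW], one deletion trace can be split into $2\ell$ independent traces of the same string. Define $p'\ge p/(2\ell)$ by $1-(1-p')^{2\ell}=p$. Send each received symbol to a $p'$-random subset of the new traces, conditioned to be nonempty. The new traces have retention probability $p'$.

Let $D$ be as in the proof of Theorem 1, for retention $p'$. For distinct strings $z,z'$, some padded trace monomial has means on $z$ and $z'$ that differ by more than $1/D$. Otherwise Proposition 4 would give the same answer for both at their first differing bit. Rescaling gives a statistic bounded by $2D$, with mean 1 on $z$ and mean 0 on $z'$.

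Let $\mathcal Z$ be a set of at most $2\ell$ strings, and let $z\in\mathcal Z$. Multiply these statistics over $z'\in\mathcal Z\setminus\{z\}$, using separate split traces. The product is bounded by $(2D)^{2\ell}$. It has mean 1 on $z$ and mean 0 on the rest of $\mathcal Z$.

There are $2^{O(\ell n)}$ such products. With $\gamma^{-2}D^{O(\ell)}$ traces, all their means can be estimated to within $\gamma/(4\ell)$. Output any distribution on at most $\ell$ strings that fits the estimates to that accuracy. Taking $\mathcal Z$ to be the union of the true and output supports shows that the total variation distance is at most $\gamma$. ∎
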